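# Higher real K-theories at odd primes: orientations, linearization, differentials and periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd. We prove that every Lubin–Tate theory with an automorphism of order $p$ is $\mu_p$-orientable, answering a question of Hahn, Senger and Wilson. We deduce, at odd primes, Hopkins' conjecture that finite subgroups of the Morava stabilizer group act linearly on the Lubin–Tate ring. We determine all differentials in the $C_p$-homotopy fixed point spectral sequence at every height. Finally, we prove an explicit periodicity theorem and vanishing line for all finite subgroups.

## 1. Introduction

The slice spectral sequence of Hill, Hopkins and Ravenel [HHR], whose regular form is due to Ullman [U], was built to compute fixed points of finite groups acting on chromatic spectra. It succeeds at the prime 2 because Real bordism supplies the slices and the differentials. At odd primes this input has been missing. We obtain its main expected consequences for Lubin–Tate theories directly.

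Throughout, $p$ is odd, $k$ is a perfect field of characteristic $p$, and $W=W(k)$. Let $\Gamma$ be a formal group of height $h<\infty$ over $k$. Let $E$ be its Lubin–Tate theory, with the $\mathbb E_\infty$-action of $\operatorname{Aut}\Gamma$ [GH], and let $\mathfrak m\subset E_0$ be the maximal ideal. If $p$ divides the order of a finite group $G\subset\operatorname{Aut}\Gamma$, then its Sylow $p$-subgroup is cyclic, say of order $p^e$, and
$$h=n(p-1),\qquad p^{e-1}\mid n .$$

### Previous results

At $p=2$, Hahn and Shi proved that $E$ is Real oriented and computed the $C_2$-spectral sequence [HS]. Linear models for cyclic 2-groups are in [BHSZ]. Vanishing lines for all finite subgroups are in [DLS], and periodicities are in [D+].

At odd primes, the corresponding results were known at height $p-1$. Hopkins and Miller computed the spectral sequence (see [N]). Hahn, Senger and Wilson defined $\mu_p$-orientations and constructed one for the Honda formal group of that height. They asked what happens at height $n(p-1)$ [HSW, Question 1].

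At greater heights even the $E_2$-page has rested on a linearization conjecture of Hopkins, also formulated by Hill–Hopkins–Ravenel and by Ray. Belmont and Ray [BR] assume it to compute the $E_2$-page for $C_9$ at height 6, and report work in progress of Ray on it. They also record the conjecture of Hill, Hopkins and Ravenel that $E_6^{hC_9}$ is 972-periodic. The differentials of Theorem C were predicted in unpublished work of Hill, Hopkins and Ravenel, and [BR] cites a conditional sketch by Hill.

OpenAI has recently announced a solution of the 3-primary Kervaire problem. I know that work only through the summary [W] and do not use it. It may overlap with the single case $(p,h)=(3,6)$ below.

### New results

**Theorem A.** For every subgroup $C\subset\operatorname{Aut}\Gamma$ of order $p$, the $C$-spectrum $E$ is $\mu_p$-orientable.

Let $M$ be the covariant Dieudonné module of $\Gamma$, placed in degree $-2$.

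**Theorem B.** For every finite $G\subset\operatorname{Aut}\Gamma$ there is a $G$-equivariant isomorphism of graded $W$-algebras
$$E_*\cong \operatorname{Sym}_W(M)[\Delta^{-1}]^\wedge_I .$$
Here $\Delta=\prod_{g\in G}gm_0$ for any $m_0\in M$ with nonzero image in $\operatorname{Lie}\Gamma$, and $I$ is the kernel of the map to $\operatorname{Sym}_k(\operatorname{Lie}\Gamma)[\Delta^{-1}]$.

Give $\hat H^{t-d}(C;E_t)$ the bidegree $(d,t)$. In the Tate spectral sequence, $d_r$ has bidegree $(-1,r-1)$. Let $u$, of bidegree $(2,0)$, be the inverse of a generator $b\in H^2(C;\mathbb Z)$. We write $\doteq$ for equality up to a factor in $\mathbb F_p^\times$.

**Theorem C.** Let $|C|=p$ and $h=n(p-1)$. Then
$$\hat H^*(C;E_*)=S[u^{\pm1}]\otimes\Lambda(\alpha_1,\dots,\alpha_n),\qquad S=k[[\sigma_1,\dots,\sigma_{n-1}]][\omega^{\pm1}],$$
where $|\sigma_i|=(0,0)$, $|\omega|=(-2,-2p)$ and $|\alpha_i|=(2p^{i-1}-1,\,2p^i-2)$. The $\alpha_i$ and all elements of $S$ are permanent cycles. All differentials follow multiplicatively from
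$$d_{2p^i-1}\big(u^{p^{i-1}}\big)\doteq\alpha_i,\qquad d_{2(p-1)(p^i-1)+1}\big(u^{p^{i-1}(p-1)}\alpha_i\big)\doteq\nu_i\qquad(1\le i\le n).$$
Here $\nu_i\in S$ is a unit multiple of $\sigma_i$ for $i<n$, and $\nu_n$ is a unit.

As usual, this determines the homotopy fixed point spectral sequence. Its differentials are the Tate differentials with source in nonnegative cohomological degree, and transfers are permanent cycles.

**Theorem D.** Let $G\subset\operatorname{Aut}\Gamma$ be finite, with Sylow $p$-subgroup of order $p^e>1$.

1. The ring $\pi_*E^{hG}$ has a unit in degree $2|G|\,p^{h/(p-1)}$. For $|G|=p$ this is the least positive degree of a unit.
2. The homotopy fixed point filtration of $\pi_*E^{hG}$ vanishes above $2p^{e-1}(p-1)(p^n-1)$.

In particular $E_6^{hC_9}$ is 486-periodic, and hence 972-periodic. We do not construct an odd-primary Real bordism spectrum, and we do not address the gap conjecture recorded in [BR].

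**The main idea.** Let $C=\langle\gamma\rangle$ permute the factors of $(\mathbb{CP}^\infty)^p$. The self-map $1-\gamma$ of this space trivializes the tensor product of the $p$ tautological line bundles. It is not injective on $E$-cohomology. On *Tate* cohomology, however, it is finite free, because $1-\gamma$ is an isogeny of $\Gamma$. An equivariant Thom class therefore exists by flat descent, and the other results are extracted from it.

## 2. The filtered Tate construction

Fix $C=\langle\gamma\rangle\subset\operatorname{Aut}\Gamma$ of order $p$, a unit $x\in E_{-2}$, and a complex orientation of $E$. Spectra are $p$-local, and actions are Borel until Section 6. Put $E_{\ge t}=\tau_{\ge t}E$. For a spectrum $Z$ with $C$-action, set
$$F^tZ=(\tau_{\ge t}Z)^{tC},\qquad T_{d,t}(Z)=\pi_dF^tZ .$$
The filtered spectrum $FZ$ gives the Tate spectral sequence. An element of $T_{d,t}(Z)$ has a *leading term* in $\hat H^{t-d}(C;\pi_tZ)$, which is a permanent cycle. We often use one symbol for both. We need three standard facts.

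**(F1)** The functor $F$ is lax symmetric monoidal and kills induced spectra. It preserves cofiber sequences that are short exact on homotopy groups. Also $\lim_tF^tZ=0$, since homotopy fixed points preserve limits and homotopy orbits preserve connectivity. So equivalences can be checked on associated graded objects.

**(F2)** Let $V$ be a virtual complex representation of real dimension $t$, with $V^C$ of real dimension $d$. Then
$$T_{d,t}(Z)\cong[S^V,Z]^C/\text{transfers}.$$
This is the norm cofiber sequence for the connective spectrum $S^{-V}\wedge\tau_{\geq t}Z$.

**(F3)** For an $\mathbb E_\infty$-ring $B$ with $C$-action, the multiplicative norm and (F2) give a ring homomorphism
$$\nu:\pi_{2j}B\to T_{2j,2jp}(B).$$
It is additive because the cross terms in the norm of a sum are transfers. The leading term of $\nu(c)$ is $(-b^{p-1})^jNc$, where $Nc=\prod_i\gamma^ic$. On leading terms, $\nu$ kills $p$ and every $\gamma c-c$.

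*Relation to slices.* By [HY], a genuine $C$-spectrum is regular slice $t$-connective exactly when it is $t$-connective and its geometric fixed points are $\lceil t/p\rceil$-connective, where the first condition refers to the underlying spectrum. The Tate square then shows that the $t$-th regular slice cover of the cofree spectrum $E$ has underlying spectrum $E_{\ge t}$ and geometric fixed points $\tau_{\ge\lceil t/p\rceil}F^tE$. Thus $FE$ is the object that governs Ullman's tower for $E$.

### Two spaces

Let $C$ permute the factors of $(S^1)^p$ cyclically, and let $Y=B(S^1)^p$. Write $L_i=\gamma^iL_0$ for the tautological line bundles. Their tensor product $L$ is an equivariant line bundle. Its circle bundle is
$$X=B\ker\big((S^1)^p\to S^1\big),$$
which is the space $\mathbb{CP}^\infty_{\mu_p}$ of [HSW].

Let $\delta:Y\to Y$ be induced by the equivariant homomorphism of tori with $\delta^*L_i=L_i\otimes L_{i+1}^{-1}$. It lifts to a map $Y\to X$, also written $\delta$, which is constant on the diagonal $\mathbb{CP}^\infty\subset Y$. In particular $\delta^*L$ is equivariantly trivial.

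We write $E^Y$ and $\tilde E^Y$ for unreduced and reduced cochains, with the conjugation action. Let $z_0$ be the Euler class of $L_0$ and put $z_i=\gamma^iz_0$. Then $E^*Y=E^*[[z_0,\dots,z_{p-1}]]$. Put
$$J=(z_0,\dots,z_{p-1}),\qquad y=\nu(z_0)\in T_{-2,-2p}(E^Y),\qquad Y_q=(\mathbb{CP}^q)^p.$$
The classes $z_i$ and $y$ are already defined over $E_{\ge0}$.

**Lemma 2.1.** We have $\hat H^*(C;E^*Y)=\hat H^*(C;E_*)[[y]]$ and $T(E^Y)=T(E)[[y]]$. For an equivariant $E_{\ge0}$-module $B$, we have $T(B^{Y_q})=\bigoplus_{j=0}^qT(B)y^j$.

*Proof.* The group $C$ freely permutes the monomials that are not powers of $Nz_0$. This proves the statements on Tate cohomology. Apply (F1), first to $Y_q$ and then to the limit over $q$. ∎

**Lemma 2.2.** Let $Q_*=\bar k[[s_1,\dots,s_{n-1}]][x^{\pm1}]$ and $s_n=1$. There is a local, $C$-invariant graded ring map $\kappa:E_*\to Q_*$ with the following property. Extend it to $\kappa:E^*Y\to Q_*[[z]]$ by $z_i\mapsto z$. Then for $1\le i\le n$,
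$$\kappa(\delta^*z_0)\equiv(\text{unit})\,s_iz^{p^i}\pmod{s_1,\dots,s_{i-1},\,z^{p^i+1}} .$$

*Proof.* Since $\operatorname{End}\Gamma$ is a domain, $\gamma$ generates a copy of $\mathcal O=\mathbb Z_p[\zeta_p]$. This makes $\Gamma$ a formal $\mathcal O$-module of $\mathcal O$-height $n$. Let $\pi$ be a uniformizer. By Drinfeld [Dr, §4], the universal deformation of $\Gamma_{\bar k}$ as a formal $\mathcal O$-module is defined modulo $\pi$ over $Q_0$, and its series $[\pi](z)$ satisfies the displayed congruences.

Let $\kappa$ classify the underlying deformation. The automorphism $\gamma$ lifts to this deformation and acts trivially on its Lie algebra, so $\kappa$ is invariant.

We have $\delta^*z_0=z_0-_E\theta(z_1)$, where $-_E$ is formal subtraction and $\theta$ expresses the chosen orientation in terms of its conjugate. By the definition of the action on $E_*$, the map $\kappa$ takes $\theta$ to the automorphism $\gamma^{\pm1}$, with sign depending on conventions. Hence $\kappa(\delta^*z_0)=[1-\gamma^{\pm1}](z)$. Finally, $1-\gamma^{\pm1}$ is a uniformizer. ∎

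## 3. The orientation

Let $R=F(E^Y)$, a filtered $\mathbb E_\infty$-ring. Let
$$R_0=\hat H^0(C;E^0Y)=\hat H^0(C;E_0)[[y/\nu(x)]].$$
The ring $E^0Y$ is finite over its invariants, which form a complete Noetherian local ring. So $R_0$ is complete Noetherian local. Each Tate cohomology group of a finite equivariant $E^0Y$-module is finite over $R_0$.

**Lemma 3.1.** Through $\delta^*:R\to R$, the target is a free module over the source with basis $1,y,\dots,y^{p^n-1}$. The coefficient of $y^{p^n}$ in $\delta^*y$ has invertible leading term.

*Proof.* Let $\sum c_jz^j$ be obtained from $\delta^*z_0$ by setting every $z_i=z$. By (F3), the leading term of $\delta^*y$ is $\sum\nu(c_j)y^j$. By Lemma 2.2, $c_j\in\mathfrak mE_*$ for $j<p^n$, and $c_{p^n}$ is a unit. Weierstrass division over $\hat H^0(C;E_0)$ gives the assertion on Tate cohomology. Now apply (F1). ∎

**Proposition 3.2.** The bundle $L$ has an equivariant Thom class. That is, some element of $\pi_{-2}(\tilde E^{\operatorname{Th}L})^{hC}$ restricts to $1$ on the fiber over the base point.

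*Proof.* Let $\mathcal M=F(\tilde E^{\operatorname{Th}L})$, an $R$-module. Restriction to the base point makes $FE$ an $R$-algebra, and $FE\simeq R/y$ as a module. We first claim that restriction to the fiber gives an equivalence
$$FE\otimes_R\mathcal M\simeq F(\Sigma^{-2}E).\tag{1}$$

Put $\mathcal L=\tilde E^*(\operatorname{Th}L)$, a free $E^*Y$-module of rank one. On associated graded objects, (1) is the Tate construction applied to
$$\mathcal L/(Nz_0)\mathcal L\longrightarrow\mathcal L/J\mathcal L .$$
The kernel of this surjection is $J$-adically complete. Its graded pieces are spanned over $\mathcal L/J\mathcal L$ by nonconstant monomials not divisible by $Nz_0$. These monomials are freely permuted, so the kernel has zero Tate cohomology. This proves (1).

Next, the trivialization of $\delta^*L$ gives a map of $R$-modules
$$R\otimes_{\delta^*,R}\mathcal M\longrightarrow F(\Sigma^{-2}E^Y).\tag{2}$$
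Both sides are complete, the left side by Lemma 3.1. Since $\delta$ preserves the base point, the reduction of (2) modulo $y$ is (1). Thus $y/\nu(x)$ acts bijectively on the homotopy groups of the associated graded of the cofiber of (2). Each of these groups is a finite $R_0$-module, so it vanishes by Nakayama's lemma. Hence (2) is an equivalence.

By Lemma 3.1, the generator of the target can therefore be written as
$$\sum_{j<p^n}y^j\,\delta^*m_j,\qquad m_j\in T(\tilde E^{\operatorname{Th}L}).$$
Restricting to the base point shows that $m_0\in T_{-2,-2}(\tilde E^{\operatorname{Th}L})$ restricts to $1$. By (F2), $m_0$ lifts to an equivariant class whose restriction is $1+\operatorname{tr}c$ for some $c\in E_0$. Subtract from this lift the transfer of $c$ times a nonequivariant Thom class. ∎

**Proposition 3.3.** The Euler class of this Thom class, in $\pi_{-2}(E^Y)^{hC}$, is the transfer of an element $w\in E^2Y$ with $w\equiv z_0\pmod{J^2}$.

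*Proof.* The map $\delta^*$ kills the Euler class, because $\delta^*L$ has an invariant nowhere vanishing section. By Lemma 3.1, $\delta^*$ is injective on $T(E^Y)$. So the Euler class is a transfer $\operatorname{tr}w$, by (F2). It vanishes at the base point, so we may take $w\in J$.

Conjugate elements have the same transfer, so we may arrange that $w\equiv cz_0\pmod{J^2}$ with $c\in E_0$. The underlying Euler class has linear term $\sum z_i$, which forces $c=1$. ∎

**Proof of Theorem A.** Let $D$ be the cofiber of the transfer $S^{-2}\to C_+\wedge S^{-2}$. Its dual $D^\vee$ is the bottom equivariant cell of $X$, and is nonequivariantly a wedge of $p-1$ two-spheres. By definition [HSW], a $\mu_p$-orientation is an equivariant map $\Sigma^\infty X\to D^\vee\wedge E$ that restricts to the unit on $D^\vee$. Since $E$ is regarded as cofree, a Borel map suffices.

The Euler class of $L$ vanishes on the circle bundle $X$. So $w|_X$ has zero transfer, and it extends to an equivariant map
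$$D\to\tilde E^X.\tag{3}$$
Consider the adjoint $\Sigma^\infty X\to D^\vee\wedge E$. Its restriction to $D^\vee$ induces an equivariant $E$-linear endomorphism of $D^\vee\wedge E$. This is an equivalence, because $w\equiv z_0\pmod{J^2}$. Composing with its inverse gives a $\mu_p$-orientation. ∎

We have $F^{-2}D\simeq\Sigma^{-1}\mathbb S^{tC}$. The image of the unit under (3) is a class
$$a\in T_{-1,-2}(\tilde E^X)=T_{-1,-2}(\tilde E_{\ge0}^X).$$
The equality holds because $X$ is simply connected. After fixing a sign, the leading term of $a$ is the class $[w]$ in $\hat H^{-1}=\ker(\operatorname{tr})/\operatorname{im}(\gamma-1)$.

**Lemma 3.4.** The module $T(E^X)$ is free over $T(E)[[y]]$ on $1$ and $a$.

*Proof.* The Gysin sequence is
$$0\to E^{*-2}Y\xrightarrow{\operatorname{tr}w}E^*Y\to E^*X\to0 .$$
Multiplication by a trace is zero on Tate cohomology, and the connecting map sends $[w]$ to $1$. Apply (F1). ∎

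## 4. Linearization

Put $V=E_{-2}/(p,\mathfrak m^2)E_{-2}$. The following first-order statement is well known; compare [DH].

**Lemma 4.1.** There is an $\operatorname{Aut}\Gamma$-equivariant isomorphism $M/p\cong V$, compatible with the maps to $\operatorname{Lie}\Gamma=E_{-2}/\mathfrak m$.

*Proof.* The ring $k'=E_0/(p,\mathfrak m^2)$ is a split square-zero extension of $k$. So the Dieudonné crystal has value $M\otimes_Wk'$ on it. The universal deformation gives an equivariant surjection from $M\otimes_W k'$ onto its Lie algebra $V$.

By Grothendieck–Messing theory [Me], deformations over square-zero extensions correspond to lifts of the quotient $M/p\to\operatorname{Lie}\Gamma$. Thus $\operatorname{Spec}k'$ is the first-order neighborhood of this point in the projective space of rank one quotients of $M/p$. The module $V$ is the restriction of $\mathcal O(1)$. Linear forms restrict isomorphically to this neighborhood. ∎

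Use Lemma 2.1 to expand
$$\delta^*a=\sum_{j\ge1}A_jy^j,\qquad A_j\in T_{2j-1,\,2jp-2}(E).$$
Let $w_j\in E_{2jp-2}$ be the coefficient of $(Nz_0)^j$ in $\delta^*w$. Since $\operatorname{tr}\delta^*w=0$, each $w_j$ has trace zero. The leading term of $A_j$ is $\pm[w_j]$ times a power of $u$. Define
$$t_i=w_{p^{i-1}},\qquad \alpha_i=A_{p^{i-1}},\qquad\nu_i=\nu(t_i),\qquad x_i=t_i(Nx)^{p^{i-1}}\in E_{-2}.$$

**Lemma 4.2.** The elements $x_1,\dots,x_n$ have trace zero and generate $V$ as a $k[C]$-module. Moreover $x_n$ is a unit, and $x_i\in\mathfrak mE_{-2}$ for $i<n$.

*Proof.* The traces vanish because $Nx$ is invariant.

The part of $\delta^*w$ supported on freely permuted monomials has trace zero. It therefore lies in the image of $\gamma-1$, and $\kappa$ kills it. Writing $f(z)=\kappa(w)=z+\cdots$, we obtain
$$\sum_j\kappa(w_j)z^{jp}=f\big(\kappa(\delta^*z_0)\big).$$
By Lemma 2.2,
$$\kappa(t_i)\equiv(\text{unit})\,s_i\pmod{s_1,\dots,s_{i-1}}.$$
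This proves the last assertion. It also shows that the $\kappa(x_i)$ are linearly independent modulo $(s_1,\dots,s_{n-1})^2$. Since $\kappa$ is invariant, the $x_i$ are linearly independent in the coinvariants $V_C$.

The module $M$ is free of rank $n$ over the discrete valuation ring $W[\zeta_p]$. So $\dim V_C=n$ by Lemma 4.1. Nakayama's lemma finishes the proof. ∎

**Proof of Theorem B.** We lift $M\to M/p\cong V$ to a $G$-equivariant $W$-linear map $M\to E_{-2}$.

Let $P$ be a Sylow $p$-subgroup. Suppose that $|P|=p^e>1$, and let $C\subset P$ have order $p$. The kernel of $\operatorname{tr}_C$ on $E_{-2}$ is a module over
$$W[P]/(\operatorname{tr}_C)=W[\zeta_{p^e}].$$
It surjects onto $V$ by Lemma 4.2. Since $M$ is free over this discrete valuation ring, a $P$-equivariant lift exists. If $P=1$, choose any lift. In either case, averaging over $G/P$ gives a $G$-equivariant lift.

Choose a basis $m_0,\dots,m_{h-1}$ of $M$ in which $m_1,\dots,m_{h-1}$ map to zero in $\operatorname{Lie}\Gamma$. The completed localized symmetric algebra is
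$$W[[m_1/m_0,\dots,m_{h-1}/m_0]][m_0^{\pm1}].$$
By Lemma 4.1, $m_0$ maps to a unit of $E_*$, and the ratios map to a basis of $\mathfrak m/(p,\mathfrak m^2)$. So the induced map to $E_*$ is an isomorphism. ∎

**Proposition 4.3.** The $E_2$-page is as stated in Theorem C, with $\omega=\nu(x_n)$ and $\sigma_i=\nu(x_i)/\nu(x_n)$. The $\alpha_i$ and the elements of $S$ are permanent cycles, and the $\nu_i$ have the stated form.

*Proof.* Consider the polynomial ring over $W$ on $n$ free $C$-orbits, generated by $X_1,\dots,X_n$. Its monomial basis shows that its Tate cohomology is $k[u^{\pm1}][NX_1,\dots,NX_n]$.

The elements $\operatorname{tr}X_i$ form an invariant regular sequence, and they act as zero on Tate cohomology. As in Lemma 3.4, killing $\operatorname{tr}X_i$ adjoins one generator $[X_i]$. Its square is zero, since its degree is odd and $p$ is odd. So the quotient has Tate cohomology
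$$k[u^{\pm1}][NX_1,\dots,NX_n]\otimes\Lambda([X_1],\dots,[X_n]).$$

By Lemma 4.2 and the preceding proof, $X_i\mapsto x_i$ identifies $E_*$ with the result of inverting $NX_n$ in this quotient and completing. Both operations are flat base changes over the invariants, so they commute with Tate cohomology. This gives $S[u^{\pm1}]\otimes\Lambda([x_i])$.

By (F3), $S$ is exactly the ring of leading terms of $\nu(E_*)$. It therefore consists of permanent cycles. Finally, $\alpha_i$ is $[x_i]$ times a unit of $S[u^{\pm1}]$, and $\nu_i$ is $\nu(x_i)$ times a unit of $S$. ∎

## 5. The differentials

As in the work of Hu and Kriz at $p=2$ [HK], the differentials come from restricting orientations to fixed points. Let
$$\partial:(HE_0)^{tC}\to\Sigma F^2E$$
be the connecting map of $E_{\ge2}\to E_{\ge0}\to HE_0$.

On the diagonal $\mathbb{CP}^q\subset Y_q$, the class $y$ is a complex orientation for $F^0E$. Indeed, on the bottom cell it is the inclusion of the fixed points of a representation sphere. Let $\xi\in H^2(\mathbb{CP}^q;\mathbb Z)$ be the standard generator. The norm of $\xi$ is the Euler class of the tautological bundle tensored with the regular representation. So in $(HE_0)^{tC}$-cohomology,
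$$y=\frac{\prod_{i\in\mathbb F_p}(\xi+ib)}{-b^{p-1}}=\xi-u^{p-1}\xi^p,\qquad\text{whence}\qquad u\xi=\sum_{l\ge0}u^{p^l}y^{p^l}.\tag{4}$$

**Lemma 5.1.** For every $i\ge1$ we have $\partial(u^{p^{i-1}})\doteq\alpha_i$ in $\pi_*F^2E$. Hence $u^{p^{i-1}}$ is a $d_r$-cycle for $r<2p^i-1$, and $d_{2p^i-1}(u^{p^{i-1}})\doteq\alpha_i$.

*Proof.* Let $Z_q=Y_q/\mathbb{CP}^q$. Take reduced cochains on $\mathbb{CP}^q\to Y_q\to Z_q$ with coefficients in $E_{\ge2}\to E_{\ge0}\to HE_0$. All nine spectra have even homotopy. So applying $F^{-2}$ gives a $3\times3$ diagram of cofiber sequences.

The entry $F^{-2}\widetilde{HE}_0^{\,Y_q}$ vanishes, because $H^2(Y_q;E_0)$ is induced. We therefore get two maps
$$F^{-2}\tilde E_{\ge0}^{Z_q}\to F^{-2}\tilde E_{\ge0}^{Y_q}\simeq F^{-2}\tilde E_{\ge2}^{Y_q}\to F^{-2}\tilde E_{\ge2}^{\mathbb{CP}^q},$$
$$F^{-2}\tilde E_{\ge0}^{Z_q}\to F^{-2}\widetilde{HE}_0^{\,Z_q}\simeq\Sigma^{-1}F^{-2}\widetilde{HE}_0^{\,\mathbb{CP}^q}\to F^{-2}\tilde E_{\ge2}^{\mathbb{CP}^q}.$$
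They agree up to sign, by the octahedral axiom.

The map $\delta:Y_q\to X$ factors through $Z_q$, so we can evaluate both maps on $\delta^*a$. The first gives $\sum_jA_jy^j$, by Lemma 2.1.

For the second, $H^2(Z_q;\mathbb Z)$ is the augmentation ideal of $\mathbb Z[C]$. The image of $\delta^*a$ comes from the generator $[z_0-z_1]$ of its group $\hat H^{-1}$. Under the connecting isomorphism, this corresponds to a generator of $\hat H^{-2}(C;\mathbb Z\xi)$, which is a nonzero multiple of $u\xi$.

Passing to the $F^2E$-cohomology of $\mathbb{CP}^q$ and using (4), we find
$$\sum_jA_jy^j\doteq\partial(u\xi)=\sum_l\partial(u^{p^l})\,y^{p^l}.$$
Compare coefficients for large $q$. The statement about differentials follows because $\alpha_i$ lies in filtration $2p^i-2$. ∎

**Lemma 5.2.** Some element of $T_{2p^n-2,\;2p(p^n-1)}(E)$ with invertible leading term maps to zero in $\pi_*F^0E$.

*Proof.* Expand $\delta^*y=\sum_{j\geq1} B_jy^j$, with $B_j\in T_{2j-2,\,2p(j-1)}(E)$. On $Y_q$ this expansion holds over $E_{\ge0}$. Since $\delta$ is constant on the diagonal, $\sum B_jy^j$ is zero in the $F^0E$-cohomology of $\mathbb{CP}^q$. So every $B_j$ maps to zero in $\pi_*F^0E$. Take $j=p^n$ and use Lemma 3.1. ∎

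Norms of coordinate-change coefficients play a similar role in [HHR], and in the work summarized in [W]. The next lemma is a form of Kudo transgression, as in Toda's differential.

**Lemma 5.3.** Put $m=2(p^i-1)$ and $U=u^{p^{i-1}}$. The class $U^{p-1}\alpha_i$ is a $d_r$-cycle for $r\le(p-1)m$, and
$$d_{(p-1)m+1}(U^{p-1}\alpha_i)\doteq c_i\nu_i ,$$
where $c_i\in\mathbb F_p$ depends only on $p$ and $i$.

*Proof.* Put $j=p^{i-1}$. Let $K$ be the filtered spectrum that equals $S^{2j-1}$ in filtrations $0<t\le m$ and is zero otherwise. Then $\operatorname{gr}^0K=S^{2j}$ and $\operatorname{gr}^mK=S^{2j-1}$. Lemma 5.1 gives a map $K\to FE$ taking these cells to $U$ and $\alpha_i$, up to scalars.

Write $D_l$ for the $l$-th extended power. The $\mathbb E_\infty$-structure gives a map $D_pK\to FE$. The graded pieces of the source are
$$\operatorname{gr}^{lm}D_pK=D_{p-l}(S^{2j})\wedge D_l(S^{2j-1}),\qquad 0\le l\le p.$$
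For $2\le l\le p-1$ this is $p$-locally zero, since $\Sigma_l$ acts by the sign and has order prime to $p$. For $l=1$ it is a sphere mapping to $U^{p-1}\alpha_i$.

So $U^{p-1}\alpha_i$ lifts to $F^mE/F^{pm}E$. Its differential is the image of a universal element of $\pi_{2jp-2}D_p(S^{2j-1})$ under the extended power of $\alpha_i$, computed in $\operatorname{gr}FE$.

Now $\operatorname{gr}FE$ is the Tate construction of the graded $\mathbb E_\infty$-ring $\{\Sigma^tHE_t\}_t$. This ring is determined functorially by the ordinary graded ring $E_*$. The class $\alpha_i$ comes from the ring map
$$\operatorname{Sym}\big((\mathbb Z_p[C]/\operatorname{tr})\cdot\mathbf t\big)\to E_*,\qquad \mathbf t\mapsto t_i,\quad |\mathbf t|=m.$$
Hence the differential is the image of a universal class in the even Tate cohomology of $\operatorname{Sym}^p$. By the calculation in Proposition 4.3, that group is spanned by $N\mathbf t$ times a power of $u$. ∎

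**Proof of Theorem C.** Put $S_i=S/(\nu_1,\dots,\nu_{i-1})$, and keep the notation $U$ and $m$. Suppose that $c_1,\dots,c_{i-1}\ne0$. We claim that page $2p^i-1$ is
$$S_i[U^{\pm1}]\otimes\Lambda(\alpha_i,\dots,\alpha_n).\tag{5}$$

For $i=1$ this follows from Proposition 4.3 and Lemma 5.1. Given (5), the differential $dU\doteq\alpha_i$ leaves
$$S_i[U^{\pm p}]\otimes\Lambda(\eta_i,\alpha_{i+1},\dots,\alpha_n),\qquad\eta_i=U^{p-1}\alpha_i.\tag{6}$$
Note that $(p-1)m+1<2p^{i+1}-1$. By Lemmas 5.1 and 5.3, every generator in (6) is a cycle before page $(p-1)m+1$. On that page the only possible differential on a generator is $d\eta_i\doteq c_i\nu_i$.

The element $\nu_i$ is a nonzerodivisor in $S_i$. So if $c_i\ne0$, the homology is
$$S_{i+1}[U^{\pm p}]\otimes\Lambda(\alpha_{i+1},\dots,\alpha_n).$$
By Lemma 5.1 this is unchanged until page $2p^{i+1}-1$. The claim follows.

It remains to show that every $c_i$ is nonzero. These constants do not depend on $\Gamma$. By induction, it suffices to prove $c_n\ne0$ using a formal group of height $n(p-1)$, assuming $c_1,\dots,c_{n-1}\neq0$. For $i=n$, (6) is
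$$k[\omega^{\pm1},u^{\pm p^n}]\otimes\Lambda(\eta_n).\tag{7}$$
By Lemma 5.2, a unit of bidegree $(2p^n-2,pm)$ must be hit from a bidegree $(2p^n-1,t)$ with $0\le t<pm$. In (7), the monomials in stem $2p^n-1$ are $\eta_n(u\omega)^{p^nl}$, and they have $t=m-2p^{n+1}l$. Only $l=0$ lies in the allowed range. So $\eta_n$ supports a nonzero differential of length $(p-1)m+1$, and $c_n\ne0$.

Since $\nu_n$ is a unit, the next page is zero. ∎

## 6. Vanishing lines and periodicity

Put $r=2(p-1)(p^n-1)$. By Theorem C, $1$ is a $d_{r+1}$-boundary. An element of $T_{0,0}(E)$ with leading term $1$ is invertible, by (F1). Therefore
$$T_{d,t}(E)\to T_{d,t-r}(E)\quad\text{is zero for all }d,t.\tag{8}$$

**Proof of Theorem D(2).** We use the norm argument of [DLS]. Let $\lambda$ be a faithful character of $C$, and let $P\supset C$ be a Sylow subgroup of $G$. By (8), the composite $S^{-q\lambda}\to S^0\to E_{\ge-r}$ is $C$-equivariantly null for some $q$. Its norm shows that
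$$S^{-q\operatorname{Ind}\lambda}\to S^0\to E_{\ge-r'},\qquad r'=p^{e-1}r,$$
is $P$-equivariantly null.

The group $P$ acts freely on the unit sphere of $\operatorname{Ind}\lambda$. So $1$ maps to zero in $\pi_0(E_{\ge-r'})^{tP}$. Thus $(E_{\ge t})^{tP}\to(E_{\ge t-r'})^{tP}$ is zero on homotopy groups. The same holds for $G$, by transfer.

When $d<t-r'$, these Tate constructions agree on $\pi_d$ with homotopy fixed points. So every element of $\pi_dE^{hG}$ of filtration $t-d>r'$ is zero. ∎

Call a virtual complex representation $V$ of $G$ a *period* if some element of $[S^V,E]^G$ is an underlying unit. Periods form a group. Norms show that induction from a subgroup preserves periods.

**Proposition 6.1.** Let $G=\langle g\rangle\subset\operatorname{Aut}\Gamma$ have order $p^e>1$, and put $f=n/p^{e-1}$. For every character $\chi$ of $G$ of order $p$, the representation $p^f(1-\chi)$ is a period.

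For $e=1$, Lemma 5.1 and (8) give $\partial(u^{p^n})=0$, since $2p^{n+1}-4\ge r$. So $u^{p^n}$ lifts to $T_{2p^n,0}(E)$. The assertion follows from (F2), because traces in $E_0$ lie in $\mathfrak m$.

Now let $e\ge2$, and let $C\subset G$ have order $p$. We use genuine equivariant commutative rings.

### Setup

For a $G$-commutative ring $B$, put $B_C=\Phi^CB$ and $B_G=\Phi^GB$. The diagonal equivalence of [HHR] gives $B_C\simeq\Phi^G(B\otimes G/C)$. So the maps $G\to G/C\to G/G$ induce natural ring maps
$$B_{\mathrm{und}}\xrightarrow{\ \psi\ }B_C\xrightarrow{\ \varphi\ }B_G,$$
where $B_{\mathrm{und}}$ is the underlying spectrum.

The element $g$ acts diagonally on $B\otimes G/C$, and trivially on its geometric fixed points. So translation of $G/C$ by $g^{-1}$ induces the usual action of $g$ on $B_C$. This gives a natural homotopy $\varphi g\simeq\varphi$, and hence a natural map
$$\bar\varphi:\operatorname{cofib}(g-1:B_C\to B_C)\to B_G .$$

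The cofree spectrum on $E_{\ge0}$ is $G$-commutative [HiM, Theorem 2.4]. So is its genuine connective cover $\mathcal E$, because norms preserve connectivity. Reduction gives a ring map $\mathcal E\to\mathcal H:=H\underline k$. The norm cofiber sequence gives
$$\mathcal E_C=\tau_{\ge0}F^0E,\qquad \mathcal H_C=\tau_{\ge0}(Hk)^{tC}.$$
Under the first identification, $\psi$ induces $\nu$. The even homotopy of $\mathcal H_C$ is $k[u]$. That of $\mathcal H_G$ is $k[u_\chi]$, where $u_\chi$ is the orientation class of $\chi$.

Let $\Lambda$ be the standard $2q$-skeleton of $B\mu_p\subset X^C$, with $q\ge p^f$. Let $\epsilon$ and $\xi$ be the generators of its mod $p$ cohomology in degrees 1 and 2. The classes $a$ and $y=\psi(z_0)$ restrict to reduced $\mathcal E_C$-cohomology classes of $\Lambda$, in degrees 1 and 2. Write $\bar a$ for the image of $a$ in $\mathcal H_C$-cohomology.

**Lemma 6.2.** We have $\bar a\doteq\psi(\epsilon)$. The classes $y^i$ for $1\le i\le q$ and $ay^i$ for $0\le i<q$ form a basis of $\tilde{\mathcal E}_C^*(\Lambda)$ over $\pi_*\mathcal E_C$.

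*Proof.* An equivariant map from the connective spectrum $D\wedge X$ to an Eilenberg–Mac Lane spectrum in degree zero is determined by its effect on $\pi_0$. Since $w\equiv z_0\pmod{J^2}$, the class $\bar a$ is the reduction of an integral class.

Let $\epsilon_C$ generate $H^1(C;\mathbb F_p)$. Since $\bar a$ comes from $F^{-2}$, it lies in the $\mathbb F_p$-span of $\epsilon$ and $\epsilon_Cu\xi$. It is nonzero, because its leading term is $[\xi]$.

The class $\psi(\epsilon)$ is the normalized total Steenrod power of $\epsilon$. It is nonzero and lies in the same span, since $P^i\epsilon=0$ for $i>0$. The total power is killed by the Bockstein [SE, VII.4]. The kernel of the Bockstein on this span is a line, so $\bar a\doteq\psi(\epsilon)$.

After base change along $\mathcal E_C\to Hk$, the proposed basis becomes the usual basis of $\tilde H^*(\Lambda;k)$, up to scalars. The map $\pi_0\mathcal E_C=\pi_0E^{hC}/\operatorname{tr}\to k$ is a local homomorphism of local rings. Apply Nakayama's lemma for perfect modules over a connective ring. ∎

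For a reduced cohomology class $c$ of $\Lambda$ with coefficients in an $\mathcal E_C$-module, write $\langle c\rangle$ for its coefficient of $y^{p^f}$ in this basis. This operation commutes with module maps.

Put $\mathcal Q=\operatorname{cofib}(g-1:\mathcal H_C\to\mathcal H_C)$. Since $g$ acts trivially on $\mathcal H_C$, the class $\bar a$ lifts along $\mathcal Q\to\Sigma\mathcal H_C$.

**Lemma 6.3.** For every lift $\tilde a\in\tilde{\mathcal Q}^0(\Lambda)$ of $\bar a$, the element $\langle\bar\varphi\tilde a\rangle$ is a nonzero multiple of $u_\chi^{p^f}$.

*Proof.* For a free $G$-space $Z$ we have
$$\Phi^G(H\underline{\mathbb F}_p\otimes Z)\simeq H\mathbb F_p\otimes(Z/G).$$
Indeed, both sides preserve colimits and agree on the free orbit. The agreement is coherent because $H\mathbb F_p$ has a contractible space of ring automorphisms.

Let $G$ rotate $S^1$, and put $B=H\underline{\mathbb F}_p\otimes S^1$. This is $\mathrm{THH}(\mathbb F_p)$ with its usual genuine $G$-structure [A+, DM+]. Collapsing the circle gives a map $B\to\mathcal H$. We use two known calculations.

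- By Bökstedt's theorem (see [HM, AR]), $\pi_*\mathrm{THH}(\mathbb F_p)=\mathbb F_p[\mu]$ with $|\mu|=2$. In mod $p$ homology, the circle operator $\sigma$ is a derivation with $\sigma\bar\tau_l=(\sigma\bar\tau_0)^{p^l}$. The module action $H_*\mathrm{THH}(\mathbb F_p)\to\pi_*\mathrm{THH}(\mathbb F_p)$ sends $\sigma\bar\tau_0$ to $\mu$.
- By [HM], $\pi_*B^{C_{p^s}}$ is polynomial over $\mathbb Z/p^{s+1}$ on a class of degree 2.

*The image of $\mu$ in $\pi_2\mathcal H_G$ is nonzero.* Let $G'\subset G$ have index $p$. Consider the cofiber sequence
$$(B^{G'})_{h(G/G')}\to B^G\to\Phi^GB.$$
Since $\pi_1B^G=0$, the group $\pi_2\Phi^GB$ surjects onto $H_1(G/G';\mathbb Z/p^e)$. This group maps nontrivially to $H_1(G/G';k)$, the corresponding group for $\mathcal H$. This proves the assertion. The same argument applies with $C$ in place of $G$.

*The choice of lift does not matter.* For $B$, the map $\varphi$ is induced by the covering $S^1/C\to S^1/G$. It multiplies $\mu$ by $p^{e-1}=0$. By naturality, $\varphi(u)=0$ in $\pi_2\mathcal H_G$. Changing $\tilde a$ changes $\langle\bar\varphi\tilde a\rangle$ by an element of $\varphi(\pi_{2p^f}\mathcal H_C)$, which is zero.

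*Computation for one lift.* The circle is the homotopy coequalizer of the identity and translation on the free orbit $G$. So the composite of $\bar\varphi$ with the map of cofibers induced by $\psi$ is
$$S^1_+\wedge H\mathbb F_p\to\mathrm{THH}(\mathbb F_p)=B_G\to\mathcal H_G,$$
where the first map is the standard one. By Lemma 6.2, we may therefore take $\bar\varphi\tilde a$ to be the image of $\sigma\epsilon\in\mathrm{THH}(\mathbb F_p)^0(\Lambda)$, up to a nonzero scalar.

The map $\epsilon:\Lambda\to\Sigma H\mathbb F_p$ takes the homology class dual to $\xi^{p^f}$ to the Milnor generator $\tau_f$, up to sign. This is $-\bar\tau_f$ modulo decomposables. So the coefficient of $\xi^{p^f}$ in $\sigma\epsilon$ is $\pm\mu^{p^f}$.

Finally, $B_G\to\mathcal H_G$ takes $\xi$ to $y$, and takes $\epsilon$ and $\mu$ to nonzero multiples of $a$ and $u_\chi$. ∎

### Proof of Proposition 6.1 for $e\ge2$

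By Lemma 3.4, we can expand $ga-a$ in $T(E^X)$. Let $D_f\in T_{2p^f-1,\,2p^{f+1}-2}(E)$ be the coefficient of $y^{p^f}$.

Write $gz_0=\sum\theta_iz_0^i$, where $g$ acts only on $E$. The endomorphism $g-1$ of $\Gamma$ has height $f$, so $\theta_{p^f}$ is a unit. We may therefore choose $c\in T_{1,2p-2}(E)$ with
$$g(c)\,\nu(\theta_{p^f})=-D_f .$$
Put $a'=a+cy\in\tilde{\mathcal E}_C^1(\Lambda)$. Since $gy=\sum\nu(\theta_i)y^i$, we get
$$\langle ga'-a'\rangle=0 .$$
The class $c$ has positive filtration, so $a'$ still maps to $\bar a$.

Let $\mathcal I_C$ and $\mathcal I_G$ be the fibers of $\mathcal E_C\to\mathcal H_C$ and $\mathcal E_G\to\mathcal H_G$. The class $ga'-a'$ vanishes in $\mathcal H_C$-cohomology. Lift it, one coefficient at a time, to a class $v\in\tilde{\mathcal I}_C^1(\Lambda)$ with $\langle v\rangle=0$.

A homotopy between the image of $v$ and $ga'-a'$ gives a nullhomotopy of $(g-1)\bar a$. Such a nullhomotopy is a lift $\tilde a$ of $\bar a$. By construction, the boundary of $\tilde a$ is the image of $\pm v$ in the cohomology of $\Lambda$ with coefficients in $\operatorname{cofib}(g-1:\mathcal I_C\to\mathcal I_C)$.

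Let $\partial_G:\mathcal H_G\to\Sigma\mathcal I_G$ be the connecting map. Naturality of $\bar\varphi$ gives $\partial_G(\bar\varphi\tilde a)=\pm\varphi(v)$. Taking coefficients,
$$\partial_G\langle\bar\varphi\tilde a\rangle=\pm\varphi\langle v\rangle=0.$$
Put $j=p^f$. By Lemma 6.3, a nonzero multiple of $u_\chi^j$ lifts to $\pi_{2j}\Phi^G\mathcal E$.

The character $\chi$ is trivial on the family $\mathcal P$ of proper subgroups. So $E\mathcal P_+\wedge S^{j\chi}\wedge\mathcal E$ is $2j$-connective. By isotropy separation, the class lifts further to $\pi_{2j}^G(S^{j\chi}\wedge\mathcal E)$.

Its image in $\pi_{2j}^G(S^{j\chi}\wedge\mathcal H)=k\cdot u_\chi^j$ is nonzero, and $u_\chi^j$ has underlying class $1$. So its underlying class in $E_0$ is nonzero modulo $\mathfrak m$, and is a unit. ∎

### Proof of Theorem D(1)

We combine the periods as is done at $p=2$ in [HHR, D+]. Let $P$ be a Sylow subgroup, let $P_i\subset P$ have order $p^i$, and put $\rho_i=\mathbb C[P/P_i]$.

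Apply Proposition 6.1 to $P_i$ and sum over its characters of order $p$. This shows that $p^n(\mathbb C[P_i/P_{i-1}]-p)$ is a period of $P_i$. Inducing up, $p^n(\rho_{i-1}-p\rho_i)$ is a period of $P$.

The representation $\rho_0$ is a period, by the norm of a unit in $E_2$. Inductively, $p^{n+i}\rho_i$ is a period for every $i$. The case $i=e$ gives a unit $\upsilon\in\pi_{2p^{n+e}}E^{hP}$.

Let $l=[G:P]$. The group $G$ acts on $E_2/\mathfrak m$ through a character of order dividing $l$. So the underlying class of $\operatorname{tr}_P^G(\upsilon^l)$ is congruent to $l\upsilon^l$ modulo $\mathfrak m$. This transfer is therefore a unit, of degree $2|G|p^n$.

Finally, let $|G|=p$, and suppose that $\pi_dE^{hG}$ contains a unit. It gives a unit of bidegree $(d,d)$ in (7), which must be a scalar multiple of some $\omega^su^{p^nl'}$. Then
$$d=-2ps=-2s+2p^nl'.$$
Hence $p^n\mid s$, and $2p^{n+1}\mid d$. ∎

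## References

[A+] V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson, M. Mandell, *Topological cyclic homology via the norm*, Doc. Math. 23 (2018).

[AR] V. Angeltveit, J. Rognes, *Hopf algebra structure on topological Hochschild homology*, Algebr. Geom. Topol. 5 (2005).

[BHSZ] A. Beaudry, M. Hill, X. D. Shi, M. Zeng, *Models of Lubin–Tate spectra via Real bordism theory*, Adv. Math. 392 (2021).

[BR] E. Belmont, R. Ray, *Towards the $p=3$ Kervaire invariant problem*, arXiv:2507.10157.

[D+] Z. Duan, M. Hill, G. Li, Y. Liu, X. D. Shi, G. Wang, Z. Xu, *Periodicity and finite complexity in higher real K-theories*, arXiv:2512.01161.

[DH] E. Devinatz, M. Hopkins, *The action of the Morava stabilizer group on the Lubin–Tate moduli space of lifts*, Amer. J. Math. 117 (1995).

[DLS] Z. Duan, G. Li, X. D. Shi, *Vanishing lines in chromatic homotopy theory*, arXiv:2204.08600.

[DM+] E. Dotto, C. Malkiewich, I. Patchkoria, S. Sagave, C. Woo, *Comparing cyclotomic structures on different models for topological Hochschild homology*, J. Topol. 12 (2019).

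[Dr] V. Drinfeld, *Elliptic modules*, Mat. Sb. 94 (1974).

[GH] P. Goerss, M. Hopkins, *Moduli spaces of commutative ring spectra*, in Structured Ring Spectra, Cambridge, 2004.

[HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[HiM] M. Hill, L. Meier, *The $C_2$-spectrum $\mathrm{Tmf}_1(3)$ and its Anderson dual*, Algebr. Geom. Topol. 17 (2017).

[HK] P. Hu, I. Kriz, *Real-oriented homotopy theory and an analogue of the Adams–Novikov spectral sequence*, Topology 40 (2001).

[HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).

[HS] J. Hahn, X. D. Shi, *Real orientations of Lubin–Tate spectra*, Invent. Math. 221 (2020).

[HSW] J. Hahn, A. Senger, D. Wilson, *Odd primary analogs of Real orientations*, arXiv:2009.12716.

[HY] M. Hill, C. Yarnall, *A new formulation of the equivariant slice filtration with applications to $C_p$-slices*, Proc. Amer. Math. Soc. 146 (2018).

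[Me] W. Messing, *The Crystals Associated to Barsotti–Tate Groups*, Lecture Notes in Math. 264, 1972.

[N] L. Nave, *The Smith–Toda complex $V((p+1)/2)$ does not exist*, Ann. of Math. 171 (2010).

[SE] N. Steenrod, D. Epstein, *Cohomology Operations*, Ann. of Math. Studies 50, 1962.

[U] J. Ullman, *On the slice spectral sequence*, Algebr. Geom. Topol. 13 (2013).

[W] *What the Machine Invented: Mining New Mathematical Instruments from OpenAI's October 2026 Release of AI-Generated Mathematics*, arXiv:2610.17090, §9.4.5.
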